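\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\fro}[1]{\|#1\|_{\rm F}}
\DeclareMathOperator{\atanh}{artanh}

\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}[The]{Definition}
\theoremstyle{definition}
\newtheorem{Rem}[The]{Remark}

\title{Intractability of some Ising models with strong spatial mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that exponential strong spatial mixing on graphs of bounded degree implies neither rapid mixing nor, unless ${\rm NP}={\rm RP}$, efficient approximate counting. The counterexamples are zero-field Ising models with the same interaction on every edge. They exist for every maximum degree $\Delta\ge3$, at every temperature below the uniqueness threshold of the $\Delta$-regular tree, and with an arbitrarily small exponential rate of volume growth. The graphs are produced by an adaptive multilevel procedure, in which each level couples replicas of the previous one with a strength read from a Monte Carlo estimate.
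\end{abstract}

\section{Introduction}

Decay of correlations is the usual explanation for the efficiency of sampling and counting algorithms in statistical physics and combinatorics. Its standard formulation is strong spatial mixing. This work asks whether that property is, by itself, enough to make a model tractable.

\subsection{Motivation and mathematical setting}

Let $G$ be a finite simple graph with $|G|$ vertices and maximum degree at most $\Delta$, and let $\beta>0$. The ferromagnetic ($\varsigma=+$) and antiferromagnetic ($\varsigma=-$) Ising measures are
\[
\mu_G^{\varsigma}(\sigma)=\frac1{Z^\varsigma(G)}\exp\Bigl(\varsigma\beta\sum_{xy\in E(G)}\sigma_x\sigma_y\Big),\qquad \sigma\in\{-1,1\}^{V(G)}.
\]
A \emph{pinning} is an assignment of spins to a set of vertices. We write $d$ for the graph distance in $G$.

\begin{Def}\label{def:ssm}
A measure $\mu$ on $\{-1,1\}^{V(G)}$ has strong spatial mixing (SSM) with constants $A<\infty$ and $\alpha<1$ if, for every vertex $v$ and all pinnings $\tau,\tau'$ of a common set which differ only on $W$,
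\[
|\mu(\sigma_v=1\mid\tau)-\mu(\sigma_v=1\mid\tau')|\le A\,\alpha^{d(v,W)}.
\]
\end{Def}

On lattices, SSM is equivalent to optimal mixing of the Glauber dynamics under all boundary conditions \cite{SZ,MO,DSVW}. On graphs whose balls grow subexponentially, it yields rapid mixing and approximate counting \cite{GMP,Weitz}, perfect sampling in linear time \cite{FGY}, and perfect sampling of a single spin in constant time \cite{AJ}. All these proofs need the decay of correlations to beat the growth of spheres. The problem is to decide whether the growth assumption can be dropped: \emph{does SSM imply rapid mixing, or at least efficient sampling and counting, on all graphs of bounded degree?} For perfect sampling of a single spin, a positive answer was recently put forward as plausible in \cite[Section 1.1]{CCLZ}. We show that the answer is negative for each of these tasks.

\subsection{The adaptive multilevel principle}

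A counterexample must have two phases, separated by a large barrier, which are nearly invisible from any single site under any boundary condition. We obtain it level by level. A block of level $k+1$ consists of $N$ replicas of the block of level $k$, joined by weak links. Each block behaves like one spin, and a site retains only a fixed fraction of its magnetization from one level to the next. This regime is unstable. Weaker links destroy the two phases, stronger links destroy SSM, and an error made at one level is compounded at the following ones.

The remedy resembles the adaptive multilevel splitting algorithm of C\'erou and Guyader \cite{CG}, as it is analyzed by Br\'ehier, Gazeau, Gouden\`ege, Leli\`evre and Rousset \cite{BGGLR}. In that analysis the level plays the role of time. Each threshold is read from the current replicas so that a prescribed fraction of them survives, and a conditional independence property is propagated by induction, whichever thresholds were selected. In our construction, the length of the links is the adaptive threshold. Given one auxiliary variable per level, our replicas are independent up to a density which is bounded in $L^2$, for every admissible choice of threshold. The unbiasedness theorem of \cite{BGGLR} is not needed.

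\subsection{Main results and outline}

Let $\beta_c(\Delta)$ be defined by $(\Delta-1)\tanh\beta_c(\Delta)=1$. For all $\Delta\ge3$, $\beta>\beta_c(\Delta)$ and $\eta\in(0,1)$, we construct graphs of maximum degree at most $\Delta$, with balls of volume $O((1+\eta)^r)$, on which both Ising measures have SSM with uniform constants. We prove the following (Theorem~\ref{th:main} and Corollary~\ref{cor}).
\begin{itemize}
\item The Glauber dynamics on these graphs may need $\exp(|G|^{1-\eta})$ steps to mix.
\item Unless ${\rm NP}={\rm RP}$, the partition function $Z^-(G)$ cannot be approximated on these graphs in polynomial time, even within a factor $\exp(|G|^{1-\eta})$.
\item SSM implies neither spectral independence nor the existence of perfect marginal samplers with constant expected cost.
\end{itemize}

Both restrictions on the parameters are optimal. The mixing time is polynomial on all graphs of maximum degree $\Delta$ if $\beta\le\beta_c(\Delta)$ \cite{MS,CLV,CCYZ}, and subexponential growth is covered by the positive results above.

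The closest earlier result is the theorem of Sly and Sun \cite{SS}, following Sly \cite{Sly}, that $Z^-$ is hard to approximate for $\beta>\beta_c(\Delta)$. Their instances are built from gadgets in which a single site feels the phase, so they violate SSM. We show that the computational threshold does not move when the input is promised to have SSM. It is known that fast relaxation does not imply spatial mixing on trees \cite{BKMP}; to our knowledge the converse implication had not been refuted. The positive results on general graphs use stronger hypotheses, such as SSM on a tree of self-avoiding walks \cite{Weitz}, decay of influences summed over spheres \cite{MS}, or coupling independence \cite{CFGZZ}. None of these can be weakened to SSM on the graph itself.

Our blocks are a bounded-degree relative of Dyson's hierarchical model at criticality \cite{Dyson,BS}. The gadget of \cite{SS} is used at level zero, where its size is constant, and the final reduction from the maximum cut problem follows the pattern of \cite{Sly}.

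Section~\ref{sec:construction} describes the construction. Section~\ref{sec:theorem} states and proves the main theorem. Section~\ref{sec:conclusion} gives its consequences and discusses its scope.

\subsection{Notation}\label{sec:notation}

We collect here some notation and the classical facts that we use.
\begin{itemize}
\item Brackets $\av{\cdot}$ denote expectation in a ferromagnet with weights $\exp(\sum J_{xy}\sigma_x\sigma_y+\sum h_x\sigma_x)$, $J_{xy}\ge0$, and $\av{f;g}$ is a covariance. A pinned spin is treated as an infinite field. By the FKG inequality, $\av{\sigma_v}$ is nondecreasing in every $h_x$.

\item Suppose that all fields are nonnegative. The GKS inequalities \cite{FV} state that $\av f\ge0$ and $\av{f;g}\ge0$ when $f,g$ are polynomials in the spins with nonnegative coefficients. The GHS inequality \cite{GHS} states that third cumulants of spins are nonpositive, that is,
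\begin{equation}\label{eq:ghs}
\av{\sigma_v;\sigma_x\sigma_y}\le\av{\sigma_x}\av{\sigma_v;\sigma_y}+\av{\sigma_y}\av{\sigma_v;\sigma_x}.
\end{equation}

\item The inequality of Ding, Song and Sun \cite{DSS} states that, in any ferromagnet, for a field $g$ with values in $[-\infty,\infty]$ and a finite field $h\ge0$,
\begin{equation}\label{eq:dss}
\av{\sigma_v}_{g+h}-\av{\sigma_v}_{g-h}\le\av{\sigma_v}_{h}-\av{\sigma_v}_{-h}.
\end{equation}

\item We set $t=\tanh\beta$. Summing over the interior spins of a path with $\lambda$ edges turns it into one edge with $\tanh J=t^\lambda$. If one end of the path is a leaf with field $f$, summing over that leaf gives the other end the field $\atanh(t^\lambda\tanh f)$, whose modulus is at most $t^\lambda|f|$. On a bipartite graph, flipping the spins of one side exchanges $\mu^+$ and $\mu^-$.

\item A random vector $Y$ is \emph{$\Gamma$-sub-Gaussian}, for a positive semidefinite matrix $\Gamma$, if $\E e^{g\cdot Y}\le e^{g\cdot\Gamma g/2}$ for all $g$. Such a vector is centered. The Frobenius norm is $\fro\cdot$, and $\one$ is the all-ones vector.

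\item There is an absolute constant $\gamma\in(0,1)$ with the following two properties. It is NP-hard to approximate the maximum cut of a $\nu$-vertex graph of maximum degree $3$ within an additive error $\gamma\nu$ \cite{AK}. For infinitely many $\nu$, there is a cubic graph on $\nu$ vertices in which every set of size between $\nu/3$ and $2\nu/3$ has at least $\gamma\nu$ outgoing edges \cite{HLW}.
\end{itemize}

\section{The adaptive multilevel construction}\label{sec:construction}

Throughout, $\Delta\ge3$, $\beta>\beta_c(\Delta)$ and $\eta\in(0,1)$ are fixed.

\subsection{Parameters and cores}

Fix an even integer $L$ such that
\[
\theta:=t^L\le 1/24\qquad\text{and}\qquad 2^{1/L}\le1+\eta .
\]
A \emph{wire} is a path with $L$ edges. Set
\[
\bar\kappa=4/\theta,\qquad U=16\bar\kappa,\qquad B_0=6/\gamma,\qquad \bar B=2B_0/\theta .
\]
Three further constants are chosen, in this order: a small $\eps\le1/(20\bar B)$, a large power of two $N$, and a large power of two $n_0\ge8N$. We write
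\[
n_k=n_0N^k,\qquad \vartheta=\theta^{1+\log_2N},\qquad \zeta=\vartheta^2/(2\bar BN^2).
\]

The assumption $\beta>\beta_c(\Delta)$ enters only through the gadget of Sly and Sun, which we state for the zero-field Ising model. Let $Q_a$ be the law of independent spins with mean $a$.

\begin{Lem}[\cite{SS}]\label{lem:core}
There is $a\in(0,1)$ such that, for all $p\ge2$ and $\delta>0$, there is a bipartite graph $H$ of maximum degree at most $\Delta$ with the following property. It has $p$ marked vertices, on the same side and of degree at most $\Delta-1$, whose joint law under $\mu_H^-$ is pointwise within a factor $e^{\delta}$ of $\frac12(Q_a+Q_{-a})$.
\end{Lem}

The marked spins have the same law under $\mu_H^+$. For small $\delta$ they are pairwise correlated, so we may take $H$ connected. Copies of $H$ are called \emph{cores}.

\subsection{Blocks and the coupling of replicas}\label{sec:blocks}

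The block of level $k$ is a connected bipartite graph $G_k$ which contains $n_k$ cores and has the following structure.
\begin{itemize}
\item There is a set $T_k$ of $n_k$ vertices of degree one, the \emph{terminals}.
\item There is a complete binary tree of wires, the \emph{backbone}, whose leaves are marked vertices, one in each core. Its other vertices have no further edges. Its root is $o_k$.
\item Some group of automorphisms of $G_k$ fixes $o_k$ and acts transitively on $T_k$.
\end{itemize}
Under $\P=\mu^+_{G_k}$, define
\[
S=\sum_{x\in T_k}\sigma_x,\quad b_k=(\E S^2)^{1/2},\quad X=\frac S{b_k},\quad Y=\sigma_{T_k}-\frac S{n_k}\one,\quad \Lambda_k(u)=\log\E e^{uX},
\]
and $m_k=\Lambda_k'$. Note that $n_k\le b_k^2\le n_k^2$, by GKS. Let $\P^u$ be the law with density proportional to $e^{uX}$, which corresponds to a field $u/b_k$ on each terminal. By transitivity, $\E^uY=0$ and $\E^u\sigma_x=b_km_k(u)/n_k$ for $x\in T_k$.

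\begin{Def}
The block $G_k$ is \emph{regular} if
\begin{enumerate}
\item[(H1)] $\E(|X|-1)^2\le\eps$;
\item[(H2)] there is $\Gamma_k$ with $\fro{\Gamma_k}\le\eps b_k^2/n_k$ such that $Y$ is $\Gamma_k$-sub-Gaussian under $\P^u$ for all $u\in\R$;
\item[(H3)] $n_k^{3/2}\le\zeta b_k^2$.
\end{enumerate}
\end{Def}

Let $F$ be a graph on $\nu\ge2$ vertices with degrees less than $N$, and let $\lambda\ge L$. The graph $G_k[F,\lambda]$ is obtained as follows.
\begin{enumerate}[(i)]
\item Take one replica of $G_k$ for each vertex $i$ of $F$.
\item Attach to each terminal a \emph{fan}, namely a wire followed by a complete binary tree of wires with $N$ leaves.
\item For each edge $ij$ of $F$ and each $x\in T_k$, join a leaf of the fan of $x$ in replica $i$ to a leaf of the fan of $x$ in replica $j$ by a path with $\lambda$ edges, called a \emph{link}. Each leaf is used at most once, and the choice of leaves does not depend on $x$.
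\item Extend the backbones by a binary tree of wires of depth $\lceil\log_2\nu\rceil$, the \emph{top tree}, whose leaves are the roots of the replicas.
\end{enumerate}

\subsection{The algorithm}\label{sec:algo}

When the leaves of a complete binary tree are indexed by $\Z/2^j\Z$, we label its nodes at depth $l$ by residues modulo $2^l$. Rotations of the leaves then extend to automorphisms of the tree. At level $k$, the algorithm may use any number $\hat b_k$ such that
\begin{equation}\label{eq:estimate}
(1-\eps)b_k^2\le\hat b_k^2\le b_k^2 .
\end{equation}

\paragraph{The initialization step ($k=0$).}
Take $n_0$ cores indexed by $\Z/n_0\Z$, each with $p=2q+2$ marked vertices. Join consecutive cores by $q$ wires, in a rotation-invariant way and using each marked vertex at most once. We call the result a \emph{ring}. In each core, one of the two remaining marked vertices is a leaf of the backbone. To the other we attach a wire, whose free end is a terminal. This defines $G_0$. Given $n_0$, we take $q$ large and then $\delta$ small.

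\paragraph{The level computation step.}
Let $\ell_k$ be the largest integer $\ell$ such that $N\vartheta^2\theta^\ell\,\hat b_k^2/n_k\ge2$. Set $s_k=\vartheta^2\theta^{\ell_k}$. By \eqref{eq:estimate},
\begin{equation}\label{eq:kappa}
\kappa_k:=Ns_kb_k^2/n_k\in[2,\bar\kappa].
\end{equation}

\paragraph{The splitting step.}
Form $G_k[F,L\ell_k]$, where $F$ is the complete graph on $\Z/N\Z$ and the edge $ij$ uses leaf number $j-i$ in replica $i$. Attach a further wire to every terminal of every replica. The result is $G_{k+1}$. Its terminals are the free ends of these wires, and $o_{k+1}$ is the root of the top tree. The automorphisms of $G_k$, applied to all replicas at once, and the rotations of $\Z/N\Z$ generate a group which is transitive on $T_{k+1}$.

\paragraph{The final step.}
The input is a graph $F$ of maximum degree $3$ on a large number $\nu$ of vertices, together with a parity $\iota\in\{0,1\}$. Iterate the two previous steps up to the level $K=\lfloor\eta\log\nu/(2\log N)\rfloor$. Let $\lambda$ be the largest integer congruent to $\iota$ modulo $L$ such that $\hat B:=\vartheta^2t^\lambda\,\hat b_K^2/n_K\ge B_0$. The output is $G^*=G_K[F,\lambda]$, and
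\begin{equation}\label{eq:B}
B:=\vartheta^2t^\lambda b_K^2/n_K\in[B_0,\bar B].
\end{equation}

Vertices outside the cores have degree at most $3$. Since $L$ is even, $G^*$ is bipartite if $\iota=0$. If $\iota=1$, every odd cycle contains a whole link of the final step.

\subsection{Effective interaction and geometry}

\begin{Lem}\label{lem:effective}
Let $G_k$ satisfy (H3), and suppose that $s=\vartheta^2(\varsigma t)^\lambda$ satisfies $|s|\le\bar Bn_k/b_k^2$. Then
\begin{equation}\label{eq:weak}
t^\lambda\le 1/(2N^2\sqrt{n_k}).
\end{equation}
Under $\mu^\varsigma$ on $G_k[F,\lambda]$, the law of the terminal spins $(\sigma^i)_{i\in F}$ of the replicas has a density with respect to $\P^{\otimes\nu}$ proportional to
\begin{equation}\label{eq:density}
D=\exp\Bigl(\frac{sb_k^2}{n_k}\sum_{ij\in E(F)}X_iX_j+s\sum_{ij\in E(F)}Y_i\cdot Y_j+R\Bigr),\qquad|R|\le\frac\nu N .
\end{equation}
The partition function is $2^{v'}(\cosh\beta)^{e'}Z^+(G_k)^\nu\,\E^{\otimes\nu}D$, where $v'$ and $e'$ count the vertices and edges added to the replicas.
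\end{Lem}

\begin{proof}
Write $n=n_k$ and $\omega=(\varsigma t)^\lambda$. The bound \eqref{eq:weak} follows from (H3) and the definition of $\zeta$. Flipping spins makes all edges outside the links ferromagnetic, without changing the terminals. We write each edge weight as $\cosh\beta\,(1\pm t\sigma_x\sigma_y)$ and sum over the new spins.

For a fixed $x\in T_k$, the fans and links contribute $\E\prod_{ij}(1+\omega y_{ij}y_{ji})$. Here $y_{ij}$ is a leaf spin of the $i$-th fan, it has mean $\vartheta\sigma_x^i$, and different fans are independent. By Jensen's inequality and $\log(1+z)\ge z-z^2$ for $|z|\le\frac12$, the logarithm of this factor is at least $s\sum_{ij}\sigma_x^i\sigma_x^j-\nu N\omega^2$. By $1+z\le e^z$ and the bounded differences inequality, it is at most $s\sum_{ij}\sigma_x^i\sigma_x^j+\nu N^2\omega^2$. Summed over $x$, the errors are at most $\nu/(4N^2)$. Moreover $\sigma^i\cdot\sigma^j=(b_k^2/n)X_iX_j+Y_i\cdot Y_j$.

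Next fix the spins of the cores, and sum over the backbone of replica $i$ from the leaves upwards. A node just above the leaves receives a field of modulus at most $2\atanh\theta\le\frac12$, and each further generation multiplies the bound by $2\theta\le\frac12$. So the root $o^i$ receives a field $f_i$ with $|f_i|\le1/n$. The top tree therefore contributes the factor
\begin{equation}\label{eq:top}
\E\prod_i(1+\sigma_{o^i}\tanh f_i)\in[e^{-2\nu/n},e^{2\nu/n}],
\end{equation}
where the expectation refers to the Ising model on the top tree alone. Since $n\ge8N$, the lemma follows.
\end{proof}

The bound \eqref{eq:top} holds for every configuration of the cores. Hence deleting the top tree of $G_{k+1}$ changes the magnetization of a core vertex by at most $8N/n_k$, whatever the fields outside the backbone. In the same way, pinning $o_k$ in $G_k$ changes it by at most $8/n_k$.

By \eqref{eq:kappa} and \eqref{eq:B}, the hypothesis on $s$ holds at each step of the algorithm. As long as the blocks are regular, \eqref{eq:weak} shows that the link lengths are at least $L$, so the algorithm is well defined.

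\begin{Lem}\label{lem:geometry}
Suppose that all blocks are regular. There are constants $c,C>0$, independent of $F$ and $k$, such that $G_k$ has diameter at most $C(k+1)$, $G^*$ has diameter at most $CK$, and the final links have length at least $cK$. Balls of radius $r$ in $G^*$ have at most $C(1+\eta)^r$ vertices, and $|G^*|\le\nu^{1+\eta}$ for large $\nu$.
\end{Lem}

\begin{proof}
A link of length $\lambda$ added to replicas of $G_k$ satisfies \eqref{eq:weak}, and also $t^\lambda\ge1/(Nn_k)$ because $b_k\le n_k$. Its length is thus of order $k+1$. It follows that every vertex of $G_k$ is within distance $O(k+1)$ of a core, and then of $o_k$ through the backbone. The same applies to $G^*$, as $\log\nu=O(K)$. Summing over the levels gives $|G^*|\le C\nu K^2N^K\le\nu N^{2K}\le\nu^{1+\eta}$.

The rotations of $\Z/n_0\Z$, applied to all copies of $G_0$ at once, are automorphisms of $G^*$. Take the quotient by this group and contract each ring to a point. This map does not increase distances, and its fibers have bounded size. In the image a ring has degree $2$, all degrees are at most $3$, and vertices of degree $3$ are at distance at least $L$ from one another. Balls of radius $r$ in the image thus have $O(2^{r/L})$ vertices.
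\end{proof}

\section{The intractability theorem}\label{sec:theorem}

\subsection{Statement of the main result}

The Glauber dynamics resamples one uniformly chosen spin at each step. Its mixing time is the number of steps needed to come within total variation distance $1/4$ of equilibrium from the worst initial state.

\begin{The}\label{th:main}
Let $\Delta\ge3$, $\beta>\beta_c(\Delta)$ and $\eta\in(0,1)$. There are $A<\infty$ and $\alpha<1$ with the following property. Let $\mathcal G$ be the class of connected graphs $G$ of maximum degree at most $\Delta$, whose balls of radius $r$ have at most $A(1+\eta)^r$ vertices, and on which both $\mu_G^+$ and $\mu_G^-$ have SSM with constants $A$ and $\alpha$.
\begin{enumerate}[(i)]
\item There are infinitely many bipartite $G\in\mathcal G$ on which the Glauber dynamics for $\mu_G^+$ and for $\mu_G^-$ have mixing time at least $\exp(|G|^{1-\eta})$.
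\item Unless ${\rm NP}={\rm RP}$, no randomized polynomial-time algorithm approximates $Z^-(G)$ within a factor $\exp(|G|^{1-\eta})$, with probability at least $3/4$, for all $G\in\mathcal G$.
\end{enumerate}
\end{The}

\subsection{Proof of Theorem~\ref{th:main}}

The proof rests on three propositions. They hold for $\eps$ small, then $N$ large, then $n_0$ large, and for every choice of estimates satisfying \eqref{eq:estimate}. The first says that regularity propagates along the levels.

\begin{Pro}\label{pro:regular}
Every block $G_k$ is regular, and $\theta N/2\le b_{k+1}/b_k\le2\theta N$.
\end{Pro}

The second says that a site of a high block is almost insensitive to the rest of the graph.

\begin{Pro}\label{pro:decay}
There are $c,C>0$ such that, in the ferromagnet on $G_k$ with $T_k\cup\{o_k\}$ pinned to $+1$, every core vertex $v$ satisfies $\av{\sigma_v}\le Ce^{-ck}$.
\end{Pro}

The third says that $G^*$ nevertheless behaves like a low-temperature Ising model on $F$. For an event $\mathcal A$ depending on the terminals of the replicas of $G_K$, let $I^\varsigma(\mathcal A)=\E^{\otimes\nu}(D\,1_{\mathcal A})$, with $D$ as in \eqref{eq:density}. Let $\xi_i$ be the point of $[-1,1]$ nearest to $X_i$, and set $\mathcal H(z)=\sum_{ij\in E(F)}z_iz_j$.

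\begin{Pro}\label{pro:weights}
For every such event $\mathcal A$ and every $z\in\{-1,1\}^\nu$,
\[
\log I^\varsigma(\mathcal A)\le B\sup_{\mathcal A}\varsigma\mathcal H(\xi)+2\nu,\qquad
\log I^\varsigma(z_iX_i>0\ \text{for all }i)\ge B\varsigma\mathcal H(z)-3\nu .
\]
\end{Pro}

The three propositions are proved in Section~\ref{sec:proofs}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Here $c$ and $C$ denote positive constants independent of $F$.

\medskip\noindent\underline{Step 1}. \emph{Decay under plus boundary conditions.}
Let $\psi_r(v)$ be the magnetization at $v$ under $\mu^+_{G^*}$ when all vertices at distance more than $r$ from $v$ are pinned to $+1$. We claim that
\begin{equation}\label{eq:psi}
\psi_r(v)\le Ce^{-cr}\qquad\text{for all $v$ and all } r\le K .
\end{equation}
We may assume that $r$ is large. Let $w$ be a core vertex with $d(v,w)\le r/2$. By Lemma~\ref{lem:geometry}, for $k=\lfloor cr\rfloor\le K$ the copy of $G_k$ containing $w$ has no pinned vertex. This copy is attached to the rest of $G^*$ only through its terminals and its root. By FKG and Proposition~\ref{pro:decay}, $\av{\sigma_w}\le Ce^{-cr}$.

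Now sum over the interiors of all wires. A link is regarded as a chain of wires; if $\iota=1$, one wire of each final link is lengthened by an edge, and its ends have degree $2$. A remaining vertex $x$ outside the cores, with $d(v,x)\le r/2$, then satisfies
\begin{equation}\label{eq:simon}
\av{\sigma_x}\le3\theta\max_{y\sim x}\av{\sigma_y},
\end{equation}
a simple case of Simon's inequality \cite{Simon}. Indeed, if $x$ has three neighbors and $\tanh J=\theta$, its conditional mean given their spins is
\[
\tfrac14(\tanh3J+\tanh J)(\sigma_1+\sigma_2+\sigma_3)+\tfrac14(\tanh3J-3\tanh J)\sigma_1\sigma_2\sigma_3 .
\]
The first coefficient is at most $\theta$, the second is nonpositive, and $\av{\sigma_1\sigma_2\sigma_3}\ge0$. If $x$ has at most two neighbors, the conditional mean is linear, with nonnegative coefficients of sum at most $2\theta$. Similarly, the magnetization inside a wire is at most the larger of the magnetizations at its ends. Starting from $v$, we iterate \eqref{eq:simon} until we reach a core or have made $\lfloor r/(2L+2)\rfloor-1$ steps. As $3\theta<1$, this proves \eqref{eq:psi}.

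\medskip\noindent\underline{Step 2}. \emph{The graph $G^*$ belongs to $\mathcal G$.}
Let $v,\tau,\tau',W$ be as in Definition~\ref{def:ssm}, with $v$ unpinned and $W\ne\emptyset$. Put $r=\min\{d(v,W)-1,\lfloor c_1K\rfloor\}$, where $c_1\in(0,1)$ is so small that $2r+1$ is less than the length of the final links. The ball of radius $r$ about $v$ then induces a bipartite graph, since otherwise $G^*$ would have an odd cycle of length at most $2r+1$. For either sign $\varsigma$, flipping spins makes the model in this ball ferromagnetic.

Inside the ball, $\tau$ and $\tau'$ define the same field $g$, with values in $\{0,\pm\infty\}$. Any configuration outside the ball adds a field between $-h$ and $h$, where $h_x$ is $\beta$ times the number of neighbors of $x$ outside the ball. By FKG and \eqref{eq:dss},
\[
|\mu_{G^*}^\varsigma(\sigma_v=1\mid\tau)-\mu_{G^*}^\varsigma(\sigma_v=1\mid\tau')|\le\tfrac12\bigl(\av{\sigma_v}_{g+h}-\av{\sigma_v}_{g-h}\bigr)\le\av{\sigma_v}_h=\psi_r(v).
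\]
The diameter of $G^*$ is at most $CK$, so $r\ge c\,d(v,W)-1$. Thus \eqref{eq:psi} gives SSM with constants independent of $F$. The bound on balls is in Lemma~\ref{lem:geometry}. This fixes $A$ and $\alpha$.

\medskip\noindent\underline{Step 3}. \emph{Slow mixing.}
Take $\iota=0$, $\hat b_k=b_k$, and for $F$ one of the cubic expanders of Section~\ref{sec:notation}. As $G^*$ is bipartite, it suffices to treat $\mu=\mu^+_{G^*}$. Let $\mathcal A$ be the event that more than $\nu/2$ of the $X_i$ are positive. By symmetry $\mu(\mathcal A)\le\frac12$. The dynamics can leave $\mathcal A$ only from the event $\mathcal A'$ that exactly $\lfloor\nu/2\rfloor+1$ of them are positive. On $\mathcal A'$, at least $\gamma\nu$ edges have $\xi_i\xi_j\le0$, so $\mathcal H(\xi)\le|E(F)|-\gamma\nu$. Proposition~\ref{pro:weights}, with $z=\one$, gives
\[
\mu(\mathcal A')/\mu(\mathcal A)\le\exp(-B\gamma\nu+5\nu)\le e^{-\nu}.
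\]
By the bottleneck bound \cite[Chapter 7]{LP}, the mixing time is at least $e^\nu/4$. Since $|G^*|^{1-\eta}\le\nu^{1-\eta^2}$, this proves (i).

\medskip\noindent\underline{Step 4}. \emph{Hardness.}
Suppose that the algorithm in (ii) exists. Let $F$ have maximum degree $3$ and maximum cut ${\rm MC}(F)$, and take $\iota=1$. The zero-field ferromagnetic Ising model can be sampled approximately, and its partition function approximated, in randomized polynomial time on every graph \cite{RW,JS}. Since $0\le S^2\le n_k^2$ and $b_k\ge1$, polynomially many samples give estimates which satisfy \eqref{eq:estimate} at all levels with probability at least $0.99$. On this event we have constructed $G^*\in\mathcal G$ in polynomial time.

The function $\mathcal H$ is multilinear, so the maximum of $-\mathcal H$ on $[-1,1]^\nu$ is attained at a vertex and equals $M=2\,{\rm MC}(F)-|E(F)|$. Lemma~\ref{lem:effective} and Proposition~\ref{pro:weights} yield
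\[
\Bigl|\log\frac{Z^-(G^*)}{2^{v'}(\cosh\beta)^{e'}Z^+(G_K)^\nu}-BM\Bigr|\le3\nu .
\]
We can approximate both the numerator and the denominator within a factor $e^\nu$. Also $|B-\hat B|\,|M|\le\eps\bar B|E(F)|\le\nu$. So, with probability at least $2/3$, we determine $\hat BM$ within $6\nu$, and hence ${\rm MC}(F)$ within $3\nu/B_0<\gamma\nu$. Then ${\rm NP}\subset{\rm BPP}$, which implies ${\rm NP}={\rm RP}$.
\end{proof}

\subsection{Proofs of Propositions~\ref{pro:regular}, \ref{pro:decay} and~\ref{pro:weights}}\label{sec:proofs}

We need three lemmas. The first fixes $\eps$. Let $\rho=\bigl(1+1/(2\cosh 2U)\bigr)^{-1}\in(\frac12,1)$.

\begin{Lem}\label{lem:H1}
For every block, $m=m_k$ is odd, concave on $\R_+$, and $0\le m'\le1$. If $\eps$ is small enough, depending only on $\theta$, then (H1) implies the following, with $\Lambda=\Lambda_k$:
\begin{enumerate}[(a)]
\item $m(1)\ge\frac34$ and $m(U)\le\frac54$; in particular $m(u)\le2u/U$ for $u\ge U$;
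\item $2\exp(2\Lambda(U)-\Lambda(2U))\ge1/\rho$;
\item $\P(X>0)\ge\frac13$, $|\E(X\mid X>0)^2-1|\le1/(3\bar B)$, and $\E\exp(3\bar B(X^2-1)_+)\le2$.
\end{enumerate}
\end{Lem}

\begin{proof}
Concavity is the GHS inequality, and $m'(0)=\E X^2=1$. In particular $\Lambda(u)\le u^2/2$. Consider any sequence of blocks satisfying (H1) with $\eps\to0$. Then $X$ converges in law to a uniform sign. By the uniform exponential moments, $\Lambda\to\log\cosh$ and $m\to\tanh$ pointwise. This gives all the claims but the last one.

Let $U_1=48\bar B$. Eventually $m(U_1)\le2$, so concavity gives $\Lambda(u)\le2|u|+u^2/U_1$. With $\mathsf g$ a standard Gaussian variable, $\E e^{6\bar BX^2}=\E\exp\Lambda(\sqrt{12\bar B}\,\mathsf g)$ is therefore bounded. So $\exp(3\bar B(X^2-1)_+)$ is bounded in $L^2$ and tends to $1$ in probability, and its mean tends to $1$.
\end{proof}

The second lemma collects standard facts on sub-Gaussian vectors; compare \cite{RV}.

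\begin{Lem}\label{lem:subgaussian}
(a) If $\E V=0$ and $\E e^{pV}\le C_0e^{p^2Q}$ for all $p\in\R$, then $\E e^V\le e^{C_1Q}$, where $C_1$ depends only on $C_0$.

(b) If $Y,Y'$ are independent and $\Gamma$-sub-Gaussian, and $|p|\,\fro\Gamma\le\frac12$, then $\E e^{pY\cdot Y'}\le2$.
\end{Lem}

\begin{proof}
(a) This is clear if $Q\ge1$ or $Q=0$. Otherwise put $V'=V/\sqrt Q$. Then $e^V\le1+V+Qe^{2|V'|}$ and $\E e^{2|V'|}\le2C_0e^4$.

(b) With $\mathsf g$ an independent standard Gaussian vector,
\[
\E e^{pY\cdot Y'}\le\E e^{p^2Y\cdot\Gamma Y/2}=\E e^{p\,\mathsf g\cdot\Gamma^{1/2}Y}\le\E e^{p^2\mathsf g\cdot\Gamma^2\mathsf g/2}=\det(I-p^2\Gamma^2)^{-1/2},
\]
and the determinant is at least $1-p^2\fro\Gamma^2$.
\end{proof}

The third lemma replaces interactions by fields. It is an integrated form of a differential inequality used in \cite{ABF}.

\begin{Lem}\label{lem:comparison}
Take a ferromagnet with nonnegative fields, a set of pairs $xy$ of vertices, and $J,M\ge0$. Let $\av\cdot_1$ be the model with an additional interaction $J$ on each pair. Let $\av\cdot_0$ be the model in which each pair instead gives an additional field $JM$ to both its ends. If $\av{\sigma_x}_0\le M$ for every end $x$, then $\av{\sigma_v}_1\le\av{\sigma_v}_0$ for every vertex $v$.
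\end{Lem}

\begin{proof}
For $z\in[0,1]$, use the interactions $zJ$ and the fields $(1-z)JM$. By \eqref{eq:ghs},
\[
\frac{d}{dz}\av{\sigma_v}_z\le J\sum_{xy}\Bigl((\av{\sigma_x}_z-M)\av{\sigma_v;\sigma_y}_z+(\av{\sigma_y}_z-M)\av{\sigma_v;\sigma_x}_z\Bigr).
\]
The covariances lie in $[0,1]$. Hence $f(z)=\max_x(\av{\sigma_x}_z-M)_+$, where $x$ ranges over the ends, is at most a constant times $\int_0^zf$. Gronwall's lemma gives $f=0$, so the derivative above is nonpositive.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:regular}]
In this proof, $c$, $C$ and the constants in $O(\cdot)$ depend only on $\theta$. In particular they do not depend on $N$, $n_0$ or $k$.

\medskip\noindent\underline{Step 1}. \emph{Level zero.}
Suppose first that the marked spins of each core have exactly the law $\frac12(Q_a+Q_{-a})$, and let $z_i\in\{-1,1\}$ denote the component of the mixture in core $i$. The wires of the ring give $(z_i)$ the weight $\prod_i(1+\theta a^2z_iz_{i+1})^q$. The backbone contributes a positive, even factor which does not depend on $q$. Given $(z_i)$, the terminals are independent with means $\theta az_i$. As $q\to\infty$, their law therefore tends to $\frac12(Q_{\theta a}+Q_{-\theta a})$. For $q$ large and then $\delta$ small, the true law of the terminals is pointwise within a factor $2$ of this mixture.

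It follows that $\E(|S|/n_0-\theta a)^2\le2/n_0$, which gives (H1) and (H3) for large $n_0$. Under $\P^u$, the law of the terminals is within a factor $4$ of a mixture of two i.i.d.\ laws. For $g\perp\one$, Hoeffding's lemma gives $\E^ue^{g\cdot\sigma}\le4e^{|g|^2/2}$. By Lemma~\ref{lem:subgaussian}(a), $Y$ is $CI$-sub-Gaussian. Finally $\fro{CI}=C\sqrt{n_0}\le C\zeta b_0^2/n_0$, which gives (H2) for large $N$.

\medskip\noindent\underline{Step 2}. \emph{Conditional independence of the replicas.}
Assume that $G_k$ is regular. We drop the index $k$, and mark the quantities of level $k+1$ with a tilde. A uniform field on $T_{k+1}$ induces a uniform field $h/b$ on the terminals of the replicas, for some $h\in\R$. By Lemma~\ref{lem:effective}, these terminals have a density with respect to $\P^{\otimes N}$ proportional to
\[
\exp\Bigl(h\sum_iX_i+\frac\kappa N\sum_{i<j}X_iX_j+s\sum_{i<j}Y_i\cdot Y_j+R\Bigr),\qquad|R|\le1 .
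\]
Put $w=\kappa/(2N)$. Up to a constant factor, the exponential of the first two terms equals
\[
\int_\R e^{-Nz^2/(2\kappa)}\prod_ie^{(z+h)X_i-wX_i^2}\,dz .
\]
Make the increasing change of variable $z+h=u+2w\,m(u)$, for which
\[
(z+h)X_i-wX_i^2=uX_i-w(X_i-m(u))^2+w\,m(u)^2 .
\]
The law of the replicas' terminals is then proportional to $\int\pi_h(du)\,e^{W_u}\,(\P^u)^{\otimes N}$, where
\[
W_u=s\sum_{i<j}Y_i\cdot Y_j-w\sum_i(X_i-m(u))^2+R
\]
and $\pi_h$ is the probability measure with density proportional to
\begin{equation}\label{eq:pi}
(1+2w\,m'(u))\exp\Bigl(N\Lambda(u)+\frac\kappa2m(u)^2-\frac N{2\kappa}\bigl(u+2w\,m(u)-h\bigr)^2\Bigr).
\end{equation}

Write $\mathbf E^u$ for expectation under $(\P^u)^{\otimes N}$. Since $m'\le1$, we have $\mathbf E^uW_u\ge-\bar\kappa/2-1$, and so $\mathbf E^ue^{W_u}\ge c$. For an upper bound, note that $2s\sum_{i<j}Y_i\cdot Y_j$ is the average, over all sets $\mathcal J$ of replicas, of
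\[
4s\Bigl(\sum_{i\in\mathcal J}Y_i\Bigr)\cdot\Bigl(\sum_{j\notin\mathcal J}Y_j\Bigr).
\]
The two sums are independent and $N\Gamma$-sub-Gaussian, and $4sN\fro\Gamma\le4\bar\kappa\eps\le\frac12$. Jensen's inequality and Lemma~\ref{lem:subgaussian}(b) give $\mathbf E^ue^{2W_u}\le2e^2$. By the Cauchy--Schwarz inequality, the expectation $\tilde\E$ in $G_{k+1}$, with the given field, therefore satisfies
\begin{equation}\label{eq:mixture}
\tilde\E f\le C\int\pi_h(du)\,(\mathbf E^uf^2)^{1/2}
\end{equation}
for every nonnegative function $f$ of the replicas' terminals.

\medskip\noindent\underline{Step 3}. \emph{Properties (H1) and (H3).}
Take $h=0$ and set $\Phi(u)=\Lambda(u)-u^2/(2\kappa)$. As $|m(u)|\le|u|$, the expression \eqref{eq:pi} is $\exp(N\Phi(u)+O(1+u^2))$. The function $\Phi'$ is concave on $\R_+$ and vanishes at $0$. By \eqref{eq:kappa} and Lemma~\ref{lem:H1}(a),
\[
\Phi'(1)\ge\tfrac14,\qquad\Phi'(2\bar\kappa)<0,\qquad\Phi''\ge-\tfrac12 .
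\]
This is where the adaptive choice of $\ell_k$ produces two phases. It follows that $\Phi'$ has a unique positive zero $u_*\in[\frac32,2\bar\kappa]$. Compare $\Phi'$ on $[1,\infty)$ with the line through $(1,\frac14)$ and $(u_*,0)$, and use $\Phi'\ge0$ on $[0,1]$. We obtain
\[
c(|u|-u_*)^2\le\Phi(u_*)-\Phi(u)\le(|u|-u_*)^2,\qquad u\in\R .
\]
Hence $\int(|u|-u_*)^2\,\pi_0(du)\le C/N$ for large $N$.

Let $m_*=m(u_*)\in[\frac34,\frac54]$ and $\bar X=\frac1N\sum_iX_i$. Under $\mathbf E^u$, the variables $X_i-m(u)$ are independent and $1$-sub-Gaussian, because $\Lambda''\le1$. Also $||m(u)|-m_*|\le||u|-u_*|$. Thus \eqref{eq:mixture} gives
\[
\tilde\E(|\bar X|-m_*)^2\le C\int\pi_0(du)\bigl((|u|-u_*)^2+N^{-1}\bigr)\le C/N .
\]
Given the old terminals, the new ones are independent, each with $\theta$ times the spin of its old terminal as mean. So $\tilde\E(\tilde S-\theta bN\bar X)^2\le Nn\le Nb^2$, and
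\[
\bigl\||\tilde S|-\theta bNm_*\bigr\|_2\le Cb\sqrt N .
\]
Therefore $\tilde b=\theta bN(m_*+O(N^{-1/2}))$ and $\tilde\E(|\tilde X|-1)^2\le C/N$. For large $N$, this proves the bounds on $\tilde b/b$ and (H1). It also proves (H3), since $\tilde n^{3/2}/\tilde b^2\le4\theta^{-2}N^{-1/2}\,n^{3/2}/b^2$.

\medskip\noindent\underline{Step 4}. \emph{Property (H2).}
Let the uniform field be arbitrary. Let $g=(g_i)_i\in(\R^{T_k})^N$ be orthogonal to $\one$, and put $c_i=(b/n)\,g_i\cdot\one$. Since $\sum_ic_i=0$, for every $u$ we have
\[
V:=\sum_ig_i\cdot\sigma^i=\sum_ig_i\cdot Y_i+\sum_ic_i(X_i-m(u)).
\]
Set $Q(g)=\sum_i(g_i\cdot\Gamma g_i+c_i^2)$. The Cauchy--Schwarz inequality gives $\mathbf E^ue^{2pV}\le e^{4p^2Q(g)}$, so \eqref{eq:mixture} gives $\tilde\E e^{pV}\le Ce^{2p^2Q(g)}$ for all $p$. By transitivity $\tilde\E V=0$, and Lemma~\ref{lem:subgaussian}(a) improves this to $\tilde\E e^{pV}\le e^{Cp^2Q(g)}$.

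Given the old terminals, the new ones are independent with means $a_1+a_2\sigma_x^i$, where $a_1$ and $a_2\in[0,1]$ depend only on the field. By Hoeffding's lemma,
\[
\tilde\E e^{g\cdot\tilde Y}\le e^{|g|^2/2}\,\tilde\E e^{a_2V}\le e^{|g|^2/2+CQ(g)} .
\]
The matrix of $Q$ is block diagonal, with $N$ blocks of Frobenius norm at most $(\eps+1)b^2/n$. Projecting onto $\one^\perp$ does not increase this norm. So $\tilde Y$ is $\tilde\Gamma$-sub-Gaussian, where $\tilde\Gamma$ does not depend on the field and
\[
\fro{\tilde\Gamma}\le\sqrt{\tilde n}+C\sqrt N\,b^2/n\le\bigl(\zeta+CN^{-1/2}\bigr)\,\tilde b^2/\tilde n .
\]
Here we used $\tilde b^2/\tilde n\ge\theta^2Nb^2/(4n)$. For large $N$, this is (H2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:decay}]
The vertex $v$ lies in nested copies of $G_0,\dots,G_k$. Let $\ph_j(u)$ be its magnetization in $G_j$ under $\P^u$. This is a nondecreasing function of $u$.

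\medskip\noindent\underline{Step 1}. \emph{Removing one level.}
Suppose that a field or a pinning on $T_{j+1}$ induces the field $h/b_j\ge0$ on the terminals of the replicas of $G_j$. We claim that the magnetization of $v$ in $G_{j+1}$ is at most
\begin{equation}\label{eq:peel}
\ph_j(u)+N^{-j},\qquad\text{where }u=\max\{U,2h\}.
\end{equation}
Deleting the top tree costs at most $8N/n_j\le N^{-j}$. Each link is an interaction $J=\atanh\theta^{\ell_j}\le2\theta^{\ell_j}$ between two fan leaves, and $NJ\le\frac12$ by \eqref{eq:weak}. We apply Lemma~\ref{lem:comparison} to these pairs, with
\[
M=2\vartheta\,b_jm_j(u)/n_j .
\]
In the model $\av\cdot_0$ the replicas are independent. Each fan passes to its terminal a field of at most
\[
N\vartheta JM\le4\kappa_jm_j(u)/b_j\le u/(2b_j),
\]
by Lemma~\ref{lem:H1}(a) and $U=16\bar\kappa$. The total field on a terminal $x$ is thus at most $u/b_j$. Hence $\av{\sigma_v}_0\le\ph_j(u)$ and $\vartheta\av{\sigma_x}_0\le M/2$. Given $\sigma_x$, a leaf $y$ of its fan has mean $\vartheta\sigma_x$ in the absence of fields, and the derivative of this mean with respect to each field is at most $1$. So $\av{\sigma_y}_0\le\vartheta\av{\sigma_x}_0+NJM\le M$. Lemma~\ref{lem:comparison} applies and proves \eqref{eq:peel}.

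A field $u/b_{j+1}$ on $T_{j+1}$ gives $h\le\theta b_ju/b_{j+1}\le2u/N$. Therefore
\begin{equation}\label{eq:recursion}
\ph_{j+1}(u)\le\ph_j(\max\{U,4u/N\})+N^{-j},\qquad u\ge0 .
\end{equation}

\medskip\noindent\underline{Step 2}. \emph{A fixed fraction is lost at each level.}
By spin-flip symmetry, $\ph_j(u)=e^{-\Lambda_j(u)}\E(\sigma_v\sinh uX)$. The GKS inequality gives
\[
\E(\sigma_v\sinh2UX)=2\,\E(\sigma_v\sinh UX\,\cosh UX)\ge2\,\E(\sigma_v\sinh UX)\,e^{\Lambda_j(U)} .
\]
By Lemma~\ref{lem:H1}(b), $\ph_j(U)\le\rho\,\ph_j(2U)$ for every $j$. Together with \eqref{eq:recursion} and $N\ge8$, this gives $\ph_{j+1}(U)\le\rho\,\ph_j(U)+N^{-j}$. Hence $\ph_j(U)\le C\rho^j$.

\medskip\noindent\underline{Step 3}. \emph{Pinned terminals.}
Let $k\ge1$. Releasing the root $o_k$ costs at most $8/n_k$. The pinned terminals induce the field $\atanh\theta\le\frac12$, so \eqref{eq:peel} applies at level $k-1$ with $2h\le b_{k-1}$. Iterating \eqref{eq:recursion}, we obtain for all $j<k$
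\[
\av{\sigma_v}\le\ph_j\Bigl(\max\bigl\{U,\,b_{k-1}(4/N)^{k-1-j}\bigr\}\Bigr)+3N^{-j}.
\]
By Proposition~\ref{pro:regular},
\[
b_{k-1}(4/N)^{k-1-j}\le b_0(8\theta)^{k-1}N^j\le b_0\,3^{1-k}N^j .
\]
For $j=\lfloor k\log2/\log N\rfloor$ and large $k$, this is at most $U$. Step 2 then concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:weights}]
We write $\E$ for $\E^{\otimes\nu}$. By \eqref{eq:density} and \eqref{eq:B},
\[
\log D=\varsigma B\mathcal H(X)+s\sum_{ij\in E(F)}Y_i\cdot Y_j+R,\qquad|R|\le\nu,\quad|s|\,\fro{\Gamma_K}\le\bar B\eps .
\]

\noindent\emph{Upper bound.}
With $r_i=(|X_i|-1)_+$, we have
\[
|X_iX_j-\xi_i\xi_j|\le r_i+r_j+r_ir_j\le\tfrac12(X_i^2-1)_++\tfrac12(X_j^2-1)_+ .
\]
As the degrees of $F$ are at most $3$, the Cauchy--Schwarz inequality gives
\[
I^\varsigma(\mathcal A)\le e^{B\sup_{\mathcal A}\varsigma\mathcal H(\xi)+\nu}\Bigl(\E e^{3B(X_1^2-1)_+}\Bigr)^{\nu/2}\Bigl(\E e^{2s\sum_{ij}Y_i\cdot Y_j}\Bigr)^{1/2}.
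\]
The first expectation is at most $2$, by Lemma~\ref{lem:H1}(c). For the second, partition $E(F)$ into five matchings. Since $10\bar B\eps\le\frac12$, H\"older's inequality and Lemma~\ref{lem:subgaussian}(b) bound it by $2^{|E(F)|/5}\le2^\nu$. The upper bound follows from $1+\log2\le2$.

\medskip\noindent\emph{Lower bound.}
The event $\{z_iX_i>0\text{ for all }i\}$ has probability at least $3^{-\nu}$. Conditionally on it, the replicas are independent, $X_i$ has mean $z_i\bar x$ with $\bar x=\E(X\mid X>0)$, and $Y_i$ has mean zero by transitivity. By Jensen's inequality, the logarithm of its weight is at least
\[
-\nu\log3+B\bar x^2\varsigma\mathcal H(z)-\nu .
\]
Lemma~\ref{lem:H1}(c) gives $B|\bar x^2-1|\,|E(F)|\le\nu/2$, and $\log3+\frac32\le3$.
\end{proof}

\section{Consequences and conclusions}\label{sec:conclusion}

For a pinning $\tau$ and distinct unpinned vertices $u,v$, let
\[
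\Psi^\tau(u,v)=\mu(\sigma_v=1\mid\tau,\sigma_u=1)-\mu(\sigma_v=1\mid\tau,\sigma_u=-1),
\]
and set $\Psi^\tau(v,v)=0$. A family of measures is \emph{spectrally independent} if the largest eigenvalues of these matrices are uniformly bounded. A \emph{perfect marginal sampler} receives $G$ and $v$, reads $\tau$ by querying one vertex at a time, and returns an exact sample of $\sigma_v$ given $\tau$.

\begin{Cor}\label{cor}
Let $\mathcal G$ be as in Theorem~\ref{th:main}. For either sign, the family $(\mu_G^\varsigma)_{G\in\mathcal G}$ is not spectrally independent, and it has no perfect marginal sampler with a bounded expected number of queries. Unless ${\rm NP}={\rm RP}$, the family $(\mu_G^-)_{G\in\mathcal G}$ has no perfect marginal sampler with polynomial expected time.
\end{Cor}

\begin{proof}
For Ising models of bounded degree at fixed $\beta$, spectral independence implies mixing in $O(|G|\log|G|)$ steps \cite{CLV}. This contradicts Theorem~\ref{th:main}(i).

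Suppose that a sampler makes at most $C$ queries on average. Run it with the same random choices on $\tau$ and on $\tau$ with $u$ pinned in addition. The outputs agree unless the first run queries $u$. Hence $\sum_u|\Psi^\tau(u,v)|\le2C$ for all $\tau$ and $v$, which would give spectral independence.

Finally, a polynomial-time marginal sampler gives a randomized approximation scheme for $Z^-(G)$ by the chain rule \cite{JVV}. This contradicts Theorem~\ref{th:main}(ii).
\end{proof}

\begin{Rem}[On what SSM does imply]
Under SSM, $Z^\varsigma(G)$ can be approximated within a factor $2$ in randomized time $\exp(O(|G|^{1-c}))$, where $c>0$ depends on $\alpha$ and $\Delta$. Indeed, draw the spins one at a time, computing each conditional law by enumeration in a ball of the largest radius $r$ with $\Delta^{r+1}\le|G|^{1/2}$, under an arbitrary extension of the current pinning outside the ball. Each conditional probability has relative error $O(|G|^{-c})$. The importance weight of the resulting configuration is an unbiased estimator of $Z^\varsigma(G)$, and is at most $\exp(O(|G|^{1-c}))$ times its mean. It suffices to average that many independent weights. So SSM always gives a subexponential algorithm, but by Theorem~\ref{th:main} not a polynomial one, unless ${\rm NP}={\rm RP}$.
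\end{Rem}

\begin{Rem}[On the scope of the result]
As usual, Definition~\ref{def:ssm} measures distances in $G$, for all pinnings. The class $\mathcal G$ is not claimed to be closed under taking subgraphs: the backbone has almost no effect on the measure, but it is responsible for the logarithmic diameter. We do not decide whether tractability follows from the stronger requirement that every subgraph have SSM in its own metric. We also do not treat the hard-core model, for which we have no substitute for \eqref{eq:dss}.
\end{Rem}

\end{document}
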